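# The Limit Shape of the Lyapunov Spectrum of the Principal Stratum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volumes of strata computed by the Eskin–Okounkov method determine the sum of the Lyapunov exponents of the Hodge bundle, but they do not determine the individual exponents. We prove that, on the principal stratum of Abelian differentials, the whole Lyapunov spectrum has a limit distribution as the genus tends to infinity. The limit is the $L^2$ Lyapunov spectrum of the Poisson translation plane of Bowen, Rafi and Vallejos. The main step is to show that the Oseledets subspaces of a large surface are in general position with respect to those of the plane.

## 1. Introduction

A *translation surface* is a compact Riemann surface $X$ with a nonzero holomorphic form $dx+i\,dy$. The *principal stratum* $\mathcal H_n$ consists of the surfaces of genus $g$ whose form has a set $\Sigma$ of $n=2g-2$ simple zeros, which we label. The periods of the form are local coordinates with values in $H^1(X,\Sigma;\mathbb C)$, a space of dimension $d=2n+1$. Lebesgue measure in these coordinates, normalized by the integer lattice, induces the *Masur–Veech* probability measure on the surfaces of a given area. A *random surface* will be one sampled from this measure, with area $n$.

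The *Teichmüller flow* $a_t$ multiplies $dx$ by $e^t$ and $dy$ by $e^{-t}$. The growth rates of the Hodge norm of homology classes along a typical orbit are the *Lyapunov exponents* $\pm\lambda_1,\dots,\pm\lambda_g$. They govern the deviations of ergodic averages of straight-line flows, and by [Fo, AV]
$$1=\lambda_1>\lambda_2>\dots>\lambda_g>0.$$

These exponents are a main reason for computing volumes of strata. Eskin and Okounkov obtained the volumes by counting covers of the torus and of the pillowcase [EO1, EO2]. Ríos-Zertuche [RZ] studied the distribution on partitions behind the second count and found its limit shape. The formula of Eskin, Kontsevich and Zorich [EKZ] turns volumes into the *sum* of the exponents. With the asymptotics of Chen, Möller and Zagier [CMZ], it gives
$$\lambda_1+\dots+\lambda_g=g/4+O(1).\tag{1}$$

Much less is known about the individual exponents. Their partial sums are bounded below by Harder–Narasimhan slopes [Yu, EKMZ], which determines the large genus limit of each fixed exponent on the hyperelliptic components. For the other components, Kontsevich and Zorich [KZ] conjectured that $\lambda_2\to1/2$. These limits concern the edge of the spectrum. We study its bulk, that is, the large volume limit in the sense of Ruelle [Ru]. We know of no earlier proof that this limit exists for a sequence of strata.

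The answer is expressed through an infinite surface.

**Definition 1.1 (Poisson translation plane [BRV]).** Take a Poisson process of intensity 2 in a plane pointed at the origin. Slit the plane radially from each point of the process to infinity, and glue a new slit plane into each cut, creating a cone angle $4\pi$. Repeat in each new plane, with an independent process and with slits directed away from its cone point, and continue indefinitely. The resulting simply connected surface is the *Poisson translation plane*.

**Theorem 1.2 (Bowen–Rafi–Vallejos [BRV, Theorem 1.1 and §1.3]).** *As $n\to\infty$, a random surface seen from a uniformly random point converges locally in law, together with its zeros, to the Poisson translation plane.*

The reference [BRV] is a research announcement, which defers the detailed proofs to a companion paper. We use the theorem as an input. Our main result is the following, proved in Section 7.

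**Theorem 1.3.** *There is a symmetric probability measure $\mathfrak m$ on $[-1,1]$ such that*
$$\frac1{2g}\sum_{i=1}^g(\delta_{\lambda_i}+\delta_{-\lambda_i})\longrightarrow\mathfrak m\qquad\text{weakly as }g\to\infty.$$
*It is the image under $z\mapsto\log|z|$ of the Brown measure of the operator that $a_1$ induces on the $L^2$ homology of the Poisson translation plane (Definition 3.2).*

Equivalently, the polygon with vertices $(k,\lambda_1+\dots+\lambda_k)$, rescaled by $1/g$, has a limit shape. By (1), $\int|s|\,d\mathfrak m=1/4$. We do not obtain a closed formula for $\mathfrak m$, and we do not treat other strata.

Local convergence by itself gives only an upper bound for the polygon. It describes what happens when $g\to\infty$ before $t\to\infty$, while the exponents are defined by taking $t\to\infty$ first. Over very long times, the fastest subspace of a finite surface might become aligned with directions that grow slowly in the plane. We must rule this out.

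We first need a connectivity property. The *prongs* of $X$ are the $4n$ horizontal segments of length 1 that start at the zeros, two to the right and two to the left of each. From each zero and each free end of a prong, draw all the vertical rays until they meet a prong. This cuts almost every surface into $10n$ rectangles. Let $\mathcal G(X)$ be the graph on $\Sigma$ with one edge for each rectangle, joining the zeros whose prongs contain its bottom and its top. In Section 2 we deduce the following from the asymptotics of the volumes.

**Proposition 1.4.** *For each $\alpha>0$ there is $\varepsilon>0$ such that the following holds with probability at least $1-\alpha$ for all large $n$. Every set of between $\alpha n$ and $(1-\alpha)n$ zeros is joined to its complement by more than $\varepsilon n$ edges of $\mathcal G(X)$.*

In Section 3 we pass to a limit in which homology has dimension 1. It contains the limit $E$ of the sum of the $\lfloor\beta n\rfloor$ fastest Oseledets lines, which has dimension $\beta$. It also contains the subspace $F_s$ of classes of the plane that grow at rate at most $s$, which has dimension $\mathfrak m((-\infty,s])$. The central statement of the paper is that these two subspaces meet as little as possible.

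**Proposition 1.5.** *If $0<\beta<1/2$ and $s$ is not an atom of $\mathfrak m$, then*
$$\dim(E\cap F_s)=\max\{0,\ \dim E+\dim F_s-1\}.$$

The proof has three parts. In Section 4 we show that $F_s$ splits over the vertical strips of the plane, and that the homology of a thin random strip almost avoids a given subspace. In Section 5 we replace $E$ by a subspace of the plane that is independent of random horizontal displacements of the zeros. In Section 6 we exhaust $F_s$ by thinner and thinner strips.

Several tools come from elsewhere. Multiplicative ergodic theorems in von Neumann algebras are due to Haagerup and Schultz [HS] and to Bowen, Hayes and Lin [BHL], and Clay [Cl] applied the former to $L^2$ chain complexes. We use ultraproducts as in [ES]. Our rounding procedure is a variant of Knuth's [Kn]. Section 5 is a form of the cavity method of random matrix theory, and the recursive subdivision in Section 6 was suggested by Arıkan's polarization [Ar].

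## 2. Expansion

In this section we prove Proposition 1.4. We attach to each surface a multicurve transverse to its horizontal foliation, and then count the resulting pairs.

**Theorem 2.1 ([CMZ]; see also [Ag]).** *The surfaces in $\mathcal H_n$ of area at most $a$ have Lebesgue measure $a^d\,2^{-n}e^{o(n)}$.*

We also label the two right prongs at each zero, which induces labels on the left ones. This multiplies the measure by $2^n$. Vertical rescaling does not change $\mathcal G(X)$, so we may sample $X$ from the set of surfaces of area at most $n$. That set has measure
$$n^de^{o(n)}.\tag{2}$$
We discard a null set, so that both foliations are minimal and the rectangles are in generic position.

**Definition 2.2 (Rounding).** Fix an integer $K\ge2$. The rectangles divide each of the two sides of a prong at *breakpoints*. Write $p$ for the distance of a breakpoint from the left end of its prong, and $\ell_e,h_e$ for the width and height of a rectangle $e$.

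The numbers $Kp$ and $K\ell_e$ satisfy two equations for each $e$. They express the width as a difference of consecutive breakpoints at the bottom and at the top, with the ends of a prong counted as $0$ and $K$. A *rounding* is an integer solution $(\hat p,\hat\ell)$ obtained by rounding each number up or down.

With suitable signs, each unknown occurs once positively and once negatively, so these are the equations of a network flow. By the integrality theorem for flows, the real solution is a convex combination of roundings. We choose the rounding that minimizes $\sum h_e\hat\ell_e$, breaking ties lexicographically in $\hat p$. Then
$$\sum h_e\hat\ell_e\le Kn.\tag{3}$$

Draw $\hat\ell_e$ vertical *strands* in each rectangle. Across each prong, join the $K$ strands below it to the $K$ strands above it, in order. We obtain a multicurve $\gamma$ transverse to the horizontal measured foliation $\mathcal F$, whose transverse length is the sum in (3).

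The surface $X$ is determined by $\mathcal F$ and the class $x=[dx]\in H^1(X,\Sigma;\mathbb R)$ [MW, Theorem 1.2]. We can therefore bound measures by integrating first in $x$ and then over the pairs $(\mathcal F,\gamma)$.

Call two prongs *adjacent* if a rectangle joins them. A prong is *thin* if it contains the top or bottom of a rectangle of width less than $1/K$. It is *clean* if neither it nor any adjacent prong is thin. A rectangle, and each strand in it, is *exceptional* if one of its two prongs is not clean or is adjacent to a prong that is not clean. Below, $c(\kappa)$ denotes quantities that do not depend on $K$ and tend to zero with $\kappa$.

**Lemma 2.3.** *Fix $(\mathcal F,\gamma)$. The classes $x$ of the surfaces that give this pair and have at most $\kappa n$ exceptional rectangles form a set of volume at most $K^{-d}e^{c(\kappa)n}$.*

*Proof of Lemma 2.3.* It suffices to show that this set has at most $e^{c(\kappa)n}$ points in each coset of $K^{-1}H^1(X,\Sigma;\mathbb Z)$.

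The pair determines the first $K$ crossings of each horizontal separatrix with $\gamma$, so it determines the strands and their heights. Closing a strand $\sigma$ along its two prongs gives a class in $H_1(X,\Sigma;\mathbb Z)$. These classes generate, because $\gamma$ and the prongs cut $X$ into discs.

Let $t(\sigma)$ be the position of the rectangle of $\sigma$ on its lower prong minus its position on its upper prong. Up to an integer determined by the pair, this is the value of $x$ on the class of $\sigma$. If $\sigma$ joins crossing number $j$ to crossing number $j'$, counted from the left, then
$$|Kt(\sigma)-(j-j')|<2.$$
So $t(\sigma)$ takes at most four values in a coset.

Specify the prongs that are not clean, of which there are at most $2\kappa n$. This identifies the exceptional strands, which fall into at most $\kappa n$ classes. Specify the values of $t$ on them too. There are $e^{c(\kappa)n}$ choices in all, and we claim that they determine $x$ within its coset.

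On each side of a clean prong, every rectangle contains a strand. The rectangles correspond to the maximal runs of consecutive strands that end at consecutive crossings of a single prong. Indeed, a breakpoint lies on a vertical segment issuing from an end of a prong, so one of the two rectangles beside it reaches that end. This is visible in $\gamma$, because the adjacent prongs are not thin. Hence every breakpoint on a clean prong has the form
$$p=\pm t(\sigma)+\text{integer},$$
where $\sigma$ is a strand meeting that prong and the formula depends only on the pair.

Suppose that $x$ and $x'$ lie in the same coset and give the same choices. Put $\Delta=K(p'-p)$ on the clean prongs and $\Delta=0$ elsewhere. This vector is integral, and it vanishes on the clean prongs that are adjacent to a prong that is not clean. It therefore extends to a solution of the homogeneous equations of both surfaces.

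It follows that $\hat p-\Delta$ is a rounding for $x$, and that $\hat p+\Delta$ is a rounding for $x'$. These two modifications change the cost, and the lexicographic order, in opposite directions. If $\Delta\neq0$, one of them improves on $\hat p$, which is impossible. So $\Delta=0$, all the $t(\sigma)$ agree, and $x=x'$. ∎

*Proof of Proposition 1.4.* Let $\kappa$ be small. The decomposition into rectangles is determined locally. By Theorem 1.2 and Markov's inequality, we can choose $K$ so that there are at most $\kappa n$ exceptional rectangles with probability at least $1-\alpha/2$.

At most $4Kn/L$ components of $\gamma$ have $L$ or more strands. Every component has a positive $y$-period, so it is not contractible. By Theorem 1.2, for each fixed $L$ the expected number with fewer than $L$ strands is $o(n)$. We may thus assume that $\gamma$ has at most $\kappa n$ components.

We now encode $(\mathcal F,\gamma)$. Mark the first crossing of each right prong with $\gamma$, and cut the surface along $\gamma$. The pieces without zeros are annuli. The other pieces, including their left boundaries, are determined by their right boundary circles, the $2n$ marks on them, and the lengths of the arcs between the marks. Suppose that there are $r$ marked circles. Each is glued to one of the $r$ left boundary circles through a stack of annuli, possibly empty.

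On each left boundary circle, take the left prong with the smallest label and extend it across the stack. The point where it arrives records the twist of the gluing. Cut the marked circles at these points, and list the resulting words in the order of those smallest labels. The *type* of the pair then consists of a linear order of the $2n$ right prongs, $r-1$ cuts in it, and the sizes of the stacks. Each linear order gives at most $e^{c(\kappa)n}$ types.

Within a type, the lengths of the $2n+r$ arcs are the $y$-periods of a generating set of $H_1(X,\Sigma;\mathbb Z)$. They are positive and have sum at most $Kn$. Choosing $d$ independent ones shows that the type has $y$-volume at most $(Kn)^d/d!$.

Take $\varepsilon=\kappa/K$. Suppose that a set of $k$ zeros, with $\alpha n\le k\le(1-\alpha)n$, has at most $\varepsilon n$ boundary edges, and colour its prongs red. At most $\kappa n$ strands join prongs of different colours. So the colour changes at most $2\kappa n$ times along the linear order, which leaves $e^{c(\kappa)n}$ colour patterns. The two right prongs of a zero have the same colour, so the number of orders with a given pattern is at most
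$$\binom nk(2k)!\,(2n-2k)!\le\frac{(2n)!}{\binom nk}\le 2^{-\alpha n}(2n)!.$$

By Lemma 2.3, the surfaces in question have measure at most
$$e^{c(\kappa)n}\,2^{-\alpha n}(2n)!\,\frac{(Kn)^d}{d!}\,K^{-d}\le e^{c(\kappa)n}\,2^{-\alpha n}n^d.$$
For small $\kappa$, this is exponentially smaller than (2). ∎

## 3. The homology of the plane

Here we construct the objects that appear in Proposition 1.5.

Fix a nonprincipal ultrafilter, and take all limits in $n$ along it. Let $\Omega_0$ and $\Omega$ be the Loeb probability spaces obtained from random surfaces and from pointed random surfaces. The fibre of $\Omega$ over $\mathbf X\in\Omega_0$ is again a probability space. By Theorem 1.2, the points at finite distance from a point of $\Omega$ form a Poisson translation plane.

The mass transport principle passes to the limit, so we may also place the root at a zero or at an edge. No cells are lost in the limit. Both the surfaces and the plane have one zero per unit area, and by counting angles their Delaunay triangulations have six edges and four triangles per zero.

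Let $\mathcal M$ be the tracial ultraproduct of the algebras of random matrices acting on complex Delaunay chains, with trace $\tau=\lim n^{-1}\mathbb E\operatorname{tr}$. Omitting the expectation gives a trace $\tau_{\mathbf X}$ on each fibre. A *subspace* is the range of a projection, and $\dim$ and $\dim_{\mathbf X}$ are the traces of that projection. Sums and images of subspaces are understood to be closed. Then
$$\dim(A+B)+\dim(A\cap B)=\dim A+\dim B.$$

An element of $\mathcal M$ is *local* if its Hilbert–Schmidt norm is carried by the entries between cells at finite distance. The local elements form a von Neumann subalgebra $\mathcal L$, and they act on the $\ell^2$ chains of each plane. Discarding the other entries gives the conditional expectation
$$\operatorname{loc}:\mathcal M\to\mathcal L.$$

Let $\mathcal R\subset\mathcal L$ consist of the operators that are Borel functions of the plane alone. The vertical flow on pointed planes is ergodic, since distant balls are built from independent Poisson data. Hence $\tau_{\mathbf X}=\tau$ on $\mathcal R$ for almost every $\mathbf X$.

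We use the algebras of affiliated operators, with convergence in measure [Lü, Chapter 8]. A family of such operators is *tight* if, for each $\varepsilon>0$, its members are uniformly bounded on subspaces of codimension at most $\varepsilon$. An equivariant matrix on the planes with finitely many nonzero entries in each row and column is affiliated. Therefore $L^2$ homology does not depend on the choice of an equivariant cell decomposition with a finite mean number of cells per zero, and it satisfies Mayer–Vietoris [Ga, Lü].

Let $V$ be the first $L^2$ homology, realized by harmonic chains. An infinite plane has no $L^2$ homology in degrees 0 and 2, so $\dim V=6-1-4=1$. The limit of the spaces $H_1(X;\mathbb C)$ lies in $V$ and has the same dimension, so it equals $V$. For $0<\beta<1/2$, we let $E\subset V$ be the limit of the sum of the Oseledets lines of $\lambda_1,\dots,\lambda_{\lfloor\beta n\rfloor}$. This subspace is not known in advance to be local.

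Let $H_t$ be the squared Hodge norm on $V$ at time $t$. By [Fo], $H_{t'}\le e^{2|t-t'|}H_t$.

**Lemma 3.1.** *There are positive forms $q_t$ on $V$, affiliated with $\mathcal R$ and equivariant under the flow, such that $e^{-3}q_t\le q_{t+1}\le e^3q_t$. The ratios between $q_t$, $H_t$, and the least squared $\ell^2$ norm of a representing cycle in the Delaunay triangulation of $a_tX$ are tight as $t$ varies.*

*Proof of Lemma 3.1.* A cocycle on the triangulation of $a_tX$ defines a piecewise constant closed form. Minimizing its energy in a cohomology class gives a form that dominates the Hodge form. Its dual $W_t$ on homology thus satisfies $W_t\le H_t$.

Conversely, a cycle can be thickened by a local rule into a Poincaré dual closed form, whose energy bounds $H_t$ from above. Both bounds are nondegenerate and affiliated with $\mathcal R$, and their laws relative to the $\ell^2$ norm do not depend on $t$. Now put
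$$q_t=\sum_{j\in\mathbb Z}e^{-3|j|}W_{t+j}.$$
The partial sums are bounded by a constant times $H_t$, so the series converges in measure and has the required properties. ∎

**Definition 3.2 (The operator $T$).** The map $a_1$ induces a trace-preserving automorphism $\theta$ of the affiliated operators on $V$, which takes $q_t$ to $q_{t+1}$. The operator $b=(q_0^{-1}q_1)^{1/2}$ is bounded for $q_0$, and it is an isometry from $(V,q_1)$ to $(V,q_0)$. Hence $A\mapsto b\,\theta(A)\,b^{-1}$ is a $*$-automorphism of the algebra of operators on $V$ that are affiliated with $\mathcal R$ and bounded for $q_0$. In the crossed product, write this automorphism as $A\mapsto u^*Au$, and set $T=ub$. Then
$$T^{*t}T^t=q_0^{-1}q_t,\qquad t=1,2,\dots$$

**Theorem 3.3 (Haagerup–Schultz [HS]).** *For any element $T$ of a tracial von Neumann algebra, the sequence $(T^{*t}T^t)^{1/2t}$ converges strongly. The distribution of the limit is the image of the Brown measure of $T$ under $z\mapsto|z|$.*

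The theorem is stated in [HS] for $\mathrm{II}_1$ factors, into which every tracial algebra embeds. Write the limit for our operator as $e^\Lambda$, and let $\mathfrak m$ be the distribution of $\Lambda$. This measure depends only on the Poisson translation plane. For a number $s$ that is not an atom of $\mathfrak m$, let $F_s$ be the spectral subspace $\{\Lambda\le s\}$.

A *section* is an affiliated operator with range in $V$. A sequence of sections $y_t$ is *$s$-slow* if $e^{-2st}y_t^*q_ty_t\to0$ in measure. By Lemma 3.1, any of our three norms may be used in this definition.

**Lemma 3.4.** *The following hold with coefficients in any tracial algebra containing $\mathcal R$.*

*(a) Every section of $F_s$ is the limit in measure of an $s$-slow sequence.*

*(b) Every tight $s$-slow sequence tends to zero in measure modulo $F_s$.*

*Proof of Lemma 3.4.* Let $f_{t,r}$ be the spectral projection of $q_0^{-1}q_t$ on $[0,e^{2rt}]$. If $r$ is not an atom, it converges strongly to the projection on $F_r$.

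For (a), take $y_t=f_{t,r_t}y$, with $r_t$ increasing to $s$ slowly enough. For (b), note that the squared $q_0$-norm of $(1-f_{t,s})y_t$ is at most $e^{-2st}y_t^*q_ty_t$. ∎

This characterization is unaffected by a bounded shift of time. So $F_s$, like $E$, is equivariant under the whole flow.

**Lemma 3.5.** *Let $A\subset\Omega$ be a Borel event of the pointed plane decorated with countably many local operators. If $A$ is invariant under the vertical flow, then it has measure 0 or 1 in almost every fibre.*

*Proof of Lemma 3.5.* The set $A$ is Lebesgue measurable along horizontal lines, so short horizontal translations change it by a set of small measure. Hence $a_tA$ is vertically invariant and, as $t\to\infty$, asymptotically invariant under horizontal translations of bounded length.

On a ball in a fixed plane, a set that is nearly invariant under both flows is nearly empty or nearly full. The law of the plane does not depend on $t$. So, with probability tending to 1, the set $a_tA$ is nearly empty or nearly full on a ball of any given radius about the root.

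Colour a zero red if $a_tA$ fills more than half of its unit ball. The expected proportion of edges of $\mathcal G$ with two colours tends to zero. Also, $a_tA$ nearly coincides with the union of the Voronoi cells of the red zeros.

Suppose that, with probability at least $c>0$, the fibre measure of $A$ lies in $[c,1-c]$. The area of a Voronoi cell is integrable. So there is $\alpha\in(0,c/4)$, independent of $t$, such that both colours have proportion greater than $\alpha$ with probability at least $c/2$. A Loeb measurable colouring agrees almost everywhere with a limit of colourings of the finite surfaces. For large $t$, this contradicts Proposition 1.4. ∎

## 4. Vertical strips

From now on $s$ is fixed and $F=F_s$. On a plane, the form $dx$ has a primitive $x$, whose additive constant we choose uniformly modulo 1. The subspaces in this section are local, and they may depend on this constant.

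**Definition 4.1 (Strips and flows).** For an interval $I\subset\mathbb R/\mathbb Z$, the components of $x^{-1}(I)$ are the *strips of type $I$*. Their space of horizontal leaves is a forest $\Gamma_I$, which we direct upwards. Its vertices are the zeros in these strips, and each has two incoming and two outgoing edges. The first homology of the strips is the space $V_I$ of $\ell^2$ *flows* on $\Gamma_I$, that is, of functions on the edges that are conserved at every vertex. It has dimension $|I|$.

At each vertex, give the two outgoing edges opposite signs $\chi=\pm1$, by an auxiliary random choice. For a flow $\varphi$, put
$$D\varphi(v)=\sum_{e\text{ leaving }v}\chi(e)\varphi(e).$$

The vertical lines that pass to the right of a zero match its incoming edges with its outgoing edges in one of the two possible ways. Those that pass to its left use the other matching. So, for a subinterval $J\subset I$, the flows in $V_J\subset V_I$ take equal values on matched edges at every zero outside $J$.

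**Lemma 4.2.** *For every finite partition of $\mathbb R/\mathbb Z$ into intervals,*
$$V=\bigoplus V_I\qquad\text{and}\qquad F=\bigoplus F_I,\quad\text{where }F_I=F\cap V_I.$$
*The subspace $F_I\subset V_I$ depends only on the strips of type $I$.*

*Proof of Lemma 4.2.* The singular horizontal leaves of the strips cut them into rectangles. This gives a cell decomposition of the plane in which the strips and their boundary lines are subcomplexes. Lines have no $L^2$ homology, so Mayer–Vietoris gives the first formula.

Let $\mathcal K_{t,I}$ be the set of Delaunay edges of $a_tX$ that are chords of a disc with no zeros in its interior, contained in a strip of type $I$. The strips become wider as $t$ grows, so the proportion of edges outside $\bigcup_I\mathcal K_{t,I}$ tends to zero.

Let $y$ be a section of $F$. By Lemma 3.4(a), it is the limit of the classes of Delaunay cycles $c_t$ with $e^{-st}c_t\to0$ in measure. Multiplying $c_t$ on the right by a projection whose codimension tends to zero, we can make it vanish outside $\bigcup_I\mathcal K_{t,I}$.

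The graphs $\mathcal K_{t,I}$ have disjoint vertex sets, so the restriction $c_{t,I}$ of $c_t$ to each of them is a cycle. Its class tends to the component of $y$ in $V_I$, and $e^{-st}c_{t,I}\to0$. By Lemma 3.4(b), this component lies in $F$.

The same argument shows that the sections of $F_I$ are exactly the limits of such cycles $c_{t,I}$. That description involves only the strips of type $I$. ∎

The next lemma concerns an invariant random forest $\Gamma$ of the above kind, together with an equivariant subspace $Z$ of its flows. Dimensions are normalized per vertex, and $P$ is the orthogonal projection onto $(DZ)^\perp$.

Independently of $(\Gamma,Z)$, choose independent uniform matchings at the vertices. They divide the edges into lines. Independently again, *keep* each vertex with probability $\delta$. Let $V^\delta$ be the space of flows that respect the matchings at all the vertices that are not kept.

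**Lemma 4.3.** *Let $v_1,v_2,\dots$ be the vertices that follow a typical edge on its line. Suppose that $A\ge1$ and*
$$\mathbb P\Big(\sum_{j\le M}P(v_j,v_j)<A^2\Big)\le\varepsilon.$$
*Then $\dim(Z\cap V^\delta)\le2\delta\,(\varepsilon+M\delta+16/A)$.*

*Proof of Lemma 4.3.* The kept vertices cut the lines into *segments*, of which there are $2\delta$ per vertex. A flow $\varphi\in V^\delta$ has a constant value $\varphi_p$ on each segment $p$.

Follow the line of a typical segment $p$ from its first edge. Let $e_j$ be the edge by which it leaves $v_j$, and put
$$w_j=\sum_{i\le j}\chi(e_i)\mathbf 1_{v_i}.$$
A line never revisits a vertex. So $Pw_j$ is a martingale, and its $j$-th increment has squared norm $P(v_j,v_j)\le1$. Let $\sigma$ be the first time at which $\|Pw_j\|^2\ge A$. By optional stopping,
$$\mathbb E\sum_{j\le\min(\sigma,M)}P(v_j,v_j)\le(\sqrt A+1)^2\le4A.$$
Call $p$ *good* if $\sigma\le M$ and none of $v_1,\dots,v_M$ is kept. The proportion of segments that are not good is at most $\varepsilon+4/A+M\delta$.

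For a good segment, let $y=Pw_\sigma$ and $p^*=\{e_1,\dots,e_\sigma\}$. If $\varphi\in Z\cap V^\delta$, then
$$0=\langle D\varphi,y\rangle=\|y\|^2\varphi_p+\sum_{p'}R(p,p')\varphi_{p'},\tag{4}$$
where
$$R(p,p')=\sum_{e\in p'\setminus p^*}\chi(e)\,\overline{y(\operatorname{tail}e)}.$$

Condition on $\Gamma$, $Z$, the kept vertices and $p^*$. This fixes $y$. Call a vertex *free* if it is neither kept nor one of $v_1,\dots,v_\sigma$. The matchings at the free vertices are still independent and uniform. Split $R=R_1+R_2$, where $R_1$ collects the edges with a free tail.

A segment that reaches a free vertex leaves it with either sign with equal probability. The cross terms in $|R_1|^2$ therefore cancel in the mean, and
$$\mathbb E\sum_{p'}|R_1(p,p')|^2\le2\|y\|^2.$$

Two different lines in a forest meet at most once. So each $R_2(p,p')$ has at most two terms, one from the first edge of $p'$ and one from a crossing with $p^*$. This gives $\sum_{p'}|R_2(p,p')|^2\le4\|y\|^2$. Altogether,
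$$\mathbb E\sum_{p'}\frac{|R(p,p')|^2}{\|y\|^4}\le\frac{12}{\|y\|^2}\le\frac{12}A.$$

Now restrict to the flows that vanish on the segments that are not good. The equations (4) take the form $(1+N)\varphi=0$, where $\|N\|_2^2\le12/A$ per segment. The kernel of $1+N$ has dimension at most $\|N\|_2^2$. Adding the proportion of segments that are not good finishes the proof. ∎

## 5. Moving the zeros

The finite surfaces are not cut into strips, so Section 4 cannot be applied to $E$ directly. In this section we find a local substitute for $E$.

Let $X^0$ be a random surface, and let $\xi_v$, for $v\in\Sigma$, be independent and uniform on $[0,1]$. At each zero $v$, cut the two right prongs along a length $\xi_v$ and reglue them crosswise. This moves $v$ to the right by $\xi_v$. Call the result $X$.

This is the real Rel deformation. It is defined when there are no horizontal saddle connections, and it preserves the Masur–Veech measure [MW, CW]. So $X$ is again a random surface, and we enlarge our spaces to include $\xi$. A bounded path in either limit plane crosses finitely many cuts. Hence the two surfaces have the same local algebra and the same $V$.

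**Lemma 5.1.** *Almost surely $E(X)=E(X^0)$.*

*Proof of Lemma 5.1.* On a finite surface, the sum of the first $k$ Oseledets lines consists of the classes whose norm decays at rate at least $\lambda_k$ in negative time. The surface $a_{-t}X$ is obtained from $a_{-t}X^0$ by moving the zeros by $e^{-t}\xi$. So their Hodge norms are comparable at the large times at which $a_{-t}X^0$ returns to a fixed compact set. Both surfaces are Oseledets regular, so every class has the same rate on both. ∎

Let $Y$ be the largest local subspace contained in $E+F$, where $F=F_s(X)$. Let $B$ be the event $\dim_{\mathbf X}(E+F)<1$. Both depend only on $X$, and both are equivariant under the flow.

**Lemma 5.2.** *There is a local subspace $Z\subset Y$ with the following properties.*

*(a) Given the plane of $X^0$, the subspace $Z$ and the indicator of $B$, the variables $\xi_v$ of that plane are independent and uniform.*

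*(b) If $Z\cap F=0$ over $B$, then $E\cap F=0$ over $B$.*

*Proof of Lemma 5.2.* We work on the Delaunay 1-chains of $X^0$. Let $e$ and $f$ be the orthogonal projections on $E$ and $F$. For $z>0$, put
$$G_z=(z+e+f)^{-1},\qquad C_z=\operatorname{loc}G_z,\qquad Q_z=C_z^{-1}-z-f.$$
Since $f$ is local, $(z+1+f)^{-1}\le C_z\le(z+f)^{-1}$. Hence $0\le Q_z\le1$. Let $Q$ be a weak limit point of $Q_{1/j}$ as $j\to\infty$, and let $Z$ be its range.

*The inclusion $Z\subset Y$.* The subspace $Y$ is the kernel of $N=\operatorname{loc}(1-e\vee f)$. From $zG_z\ge1-e\vee f$ we get $zC_z\ge N$. So
$$\tau(Q_zN)\le\tau(C_z^{-1}N)\le z\,\tau(1).$$
Thus $\tau(QN)=0$, which means that $Z\subset Y$.

*Property (b).* The parallel sum $f:h=f-f(f+h)^{-1}f$ of positive operators is monotone in both arguments and is at most $h$. Therefore
$$\tfrac12\operatorname{loc}(e\wedge f)\le\operatorname{loc}\big(f:(z+e)\big)=f-fC_zf=f:(z+Q_z)\le z+Q_z.$$
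So $\operatorname{loc}(e\wedge f)$ is bounded by both $2Q$ and $f$, and its range lies in $Z\cap F$. As $\operatorname{loc}$ is faithful, (b) follows.

*Property (a).* The projection $f$ is a Borel function of the plane of $X^0$ and of its variables $\xi_v$. It is thus an $L^2$ limit of operators $0\le f_R\le1$ of finite range, whose entries depend only on a bounded neighbourhood. These operators are also defined on the finite surfaces.

Replace $f$ by $f_R$ for the moment, and resample the $\xi_v$ in a ball about the root. By Lemma 5.1, $e$ does not change. The operator $f_R$ changes by a matrix $\Delta$ supported on finitely many edges of the plane of the root. The resolvent identity $G_z'=G_z-G_z\Delta G_z'$, restricted to that plane, reads
$$C_z'=C_z-C_z\Delta C_z',\qquad\text{that is,}\qquad (C_z')^{-1}=C_z^{-1}+\Delta.$$
So $Q_z$ is unchanged on the plane. Resampling preserves the law, so this persists when we let $f_R\to f$. It also persists for $Q$, which is an $L^2$ limit of convex combinations of the $Q_{1/j}$.

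The event $B$ is unchanged too. It is determined by the fibre traces of polynomials in $e$ and the $f_R$, and these ignore perturbations of finite rank. Since the ball was arbitrary, (a) follows. ∎

## 6. General position

*Proof of Proposition 1.5.* The fibre dimensions of $E$ and $F$ are almost surely constant. It is therefore enough to show that, in almost every fibre, either $E+F=V$ or $E\cap F=0$. By Lemma 5.2(b), it suffices to prove that $Z\cap F=0$ over $B$. We assume that $B$ has positive probability and condition on it throughout.

*Step 1: a bound that holds at every scale.* Given $w>0$ and a pointed plane, cut the plane along the vertical lines on which
$$x-x(\text{root})\in w(\mathbb Z+\tfrac12).$$
By Lemma 4.2, the maps $D$ of the resulting strips combine into a map $D_w:V\to\ell^2(\Sigma)$. Let $P_w$ be the projection onto $(D_wY)^\perp$. Let $v_1,v_2,\dots$ be the zeros in the strip of the root that the vertical ray above the root passes.

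In each fibre, the trace of $P_w$, averaged over the position of the cuts, is at least $1-\dim_{\mathbf X}Y>0$. By Poincaré recurrence, the event
$$\sum_jP_w(v_j,v_j)=\infty$$
has positive measure in each fibre. It is invariant under the vertical flow, so it is almost sure by Lemma 3.5. The same holds if we start from a typical edge of the forest, since the two rooted laws have the same null sets.

The law of this sequence does not depend on $w$, because $Y$ and $B$ are equivariant under the flow. So, given $\varepsilon\in(0,1)$, there is an integer $M$ such that, for every $w$,
$$\mathbb P\Big(\sum_{j\le M}P_w(v_j,v_j)<\varepsilon^{-2}\Big)\le\varepsilon.\tag{5}$$
Fix an odd integer $m\ge M/\varepsilon$, and put $\delta=1/m$.

*Step 2: adding one thin strip.* Let $I$ be an interval of length $w\le\varepsilon\delta$, where $1/w$ is an integer. Let $J$ be its central subinterval of length $\delta w$. Let $U$ be a finite union of intervals disjoint from $I$, and let $F_U$ be the corresponding summand of $F$. We claim that
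$$\dim\big((Z+F_U)\cap V_J\big)\le42\,\varepsilon|J|.\tag{6}$$

Condition on the following data:

- the plane of $X^0$, the subspace $Z$, and the additive constant of $x$;
- the position of every zero that lands outside the strips of type $I$;
- for each other zero, the lift of $I$ to $\mathbb R$ in which it lands.

Moving zeros horizontally inside their strips changes neither $\Gamma_I$ nor the other strips, nor their embeddings in homology. By Lemma 4.2, the subspace $Z'=(Z+F_U)\cap V_I$ is therefore determined by these data.

Since $Z'\subset Y$, the projection $P$ onto $(DZ')^\perp$ satisfies $P(v,v)\ge P_w(v,v)$ at every vertex of $\Gamma_I$. Here the cuts defining $P_w$ are aligned with $I$.

By Lemma 5.2(a), the positions of the vertices of $\Gamma_I$ are conditionally independent. They are uniform in $I$, except when the lift of $I$ contains an endpoint of the range of that zero. Such *irregular* vertices have proportion at most $2w$.

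Keep a vertex if it lies in $J$, and give it the matching made by the central lines of the strips. At the regular vertices these choices are exactly those of Lemma 4.3. At the irregular vertices, replace them by new independent choices with the correct law.

This replacement alters at most one linear condition at each irregular vertex, and it changes the probability in (5) by at most $2Mw$. Lemma 4.3, with $A=1/\varepsilon$, now bounds the left side of (6) by
$$w\big[\,2\delta(\varepsilon+2Mw+M\delta+16\varepsilon)+2w\,\big]\le42\,\varepsilon\delta w.$$

*Step 3: exhausting the circle.* Divide $\mathbb R/\mathbb Z$ into equal intervals of length at most $\varepsilon\delta$, and start with $U=\emptyset$. Take the intervals one at a time, divide each into $m$ equal parts, and add the central part $J$ to $U$. Then do the same with all the remaining parts, and continue.

At each addition $F_J\subset V_J$, so by (6) the dimension of $Z+F_U$ increases by at least $\dim F_J-42\varepsilon|J|$. At every stage, therefore,
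$$\dim(Z+F_U)\ge\dim Z+\dim F_U-42\varepsilon.$$
After $j$ generations, the complement of $U$ has length $(1-\delta)^j$. By Lemma 4.2, $\dim F_U\to\dim F$. It follows that $\dim(Z\cap F)\le42\varepsilon$, and $\varepsilon$ was arbitrary. ∎

## 7. The limit shape

For a probability measure $\mu$ on $\mathbb R$, let $\mu^\beta$ be its upper part of mass $\beta$. It is defined by
$$\mu^\beta((-\infty,s])=\max\{0,\ \beta+\mu((-\infty,s])-1\}.$$

*Proof of Theorem 1.3.* Let $\mu_t$ be the spectral distribution of $\frac1{2t}\log(H_0^{-1}H_t)$ on $V$. Let $\nu_t$ be the corresponding distribution for the restrictions of $H_0$ and $H_t$ to $E$, which has mass $\beta$. Both are supported in $[-1,1]$, and $\mu_t$ is symmetric because the cocycle is symplectic.

On a finite surface, the mean logarithmic growth of volume in an invariant subbundle is the sum of its exponents. So, for every $t$,
$$\int r\,d\nu_t(r)=L(\beta):=\lim_n\frac{\lambda_1+\dots+\lambda_{\lfloor\beta n\rfloor}}n.\tag{7}$$

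Let $r<s$, where $s$ is not an atom of $\mathfrak m$. Let $p_t\le e$ be the projection on the spectral subspace of $\nu_t$ for $(-\infty,r]$. The sequence $p_t$ is tight and $s$-slow. By Lemma 3.4(b), $(1-f)p_t\to0$ in measure, where $f$ is the projection on $F_s$. The kernel of $1-f$ on $E$ is $E\cap F_s$. Hence, by Proposition 1.5,
$$\limsup_{t\to\infty}\nu_t((-\infty,r])\le\dim(E\cap F_s)=\mathfrak m^\beta((-\infty,s]).\tag{8}$$

The same argument with $V$ in place of $E$ gives $\limsup\mu_t((-\infty,r])\le\dim F_s$. Lemma 3.4(a), applied to the section $f$, gives $\liminf\mu_t((-\infty,s])\ge\dim F_s$. Thus $\mu_t\to\mathfrak m$. In particular, $\mathfrak m$ is symmetric and supported in $[-1,1]$.

From (7) and (8) we obtain $L(\beta)\ge\int r\,d\mathfrak m^\beta$. The minimax principle gives $\int r\,d\nu_t\le\int r\,d\mu_t^\beta$, and letting $t\to\infty$ yields the opposite inequality. So
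$$L(\beta)=\int r\,d\mathfrak m^\beta(r),\qquad0<\beta<\tfrac12.$$

The right side does not depend on the ultrafilter, so the limit in (7) is an ordinary limit. The rescaled polygons of partial sums are concave, so their slopes converge wherever $L$ is differentiable. These slopes are the quantiles of the positive exponents, and $L'$ is the corresponding quantile function of $\mathfrak m$. By symmetry, the distribution of all $2g$ exponents converges to $\mathfrak m$. ∎
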